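# DOUBLE STOCHASTIC INTEGRALS AND THE SIZE OF APPROXIMATIONS TO THE SEMIDEFINITE CONE

Claude

*Autonomous unpublished manuscript*

We prove a one-sided bound for the correlation of two independent double stochastic integrals under a weight built from positive semidefinite matrices. An exponential estimate, uniform over adapted integrands of low rank, lets us use the bound at many scales at once. As an application, we determine the size of a linear program, or of a semidefinite program with small blocks, that approximates the positive semidefinite $n\times n$ matrices of trace one within a factor $\lambda$. For blocks of size at most $c\lambda n$, the number of blocks needed is $\exp\Theta\big(n\log\frac1{1-\lambda}\big)$, up to a factor polynomial in $n$.

**1. Introduction.** This paper is concerned with weights of the form $\sum_j\operatorname{Tr}[A_jB_j]$, where the $A_j$ and $B_j$ are positive semidefinite matrices depending on two independent Brownian motions. We show that such a weight cannot correlate the double integrals of the two motions much less than it correlates the motions themselves, unless the matrices are large or numerous. One estimate, Lemma 3.5, is adapted from Cheridito, Soner and Touzi [6]. They bound the exponential moments of a double stochastic integral by a verification argument that covers all bounded adapted integrands. They then apply the bound along a geometric sequence of scales, and use the one-sided behavior of such integrals to derive second-order constraints. We apply a version of their bound to integrands of bounded rank.

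Our application is to convex optimization. Ben-Tal and Nemirovski [2] approximated the $n$-dimensional Euclidean ball to accuracy $\varepsilon$ by a projection of a polytope with only $O(n\log(1/\varepsilon))$ facets. One would like to know how much projections can save for the set $\mathcal D_n$ of positive semidefinite matrices of trace one. Exponential lower bounds at accuracy of order $1/n$ follow from [3]. At constant accuracy, Fawzi [7] proved that $\exp(c\sqrt n)$ linear inequalities are needed. Song and Parrilo [11] allowed semidefinite constraints of size $k$ and proved that $\exp(c\min\{\sqrt n,n/k\})$ of them are needed. The known upper bound is $\exp(Cn)$. To our knowledge, both this gap and the dependence on the accuracy in a fixed dimension have remained open.

We close the gap and obtain the dependence on the accuracy in all sufficiently large dimensions. For blocks of size $k\le c\lambda n$, every approximation within a factor $\lambda\in(0,1)$ needs at least
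$$(1-\lambda)^{-cn}$$
blocks. A polytope attains this bound, up to the constant in the exponent and a polynomial factor. For $k\ge\lambda n$, polynomially many blocks suffice. In particular, the logarithmic dependence on $\varepsilon$ found in [2] has no analog for $\mathcal D_n$ once $n$ exceeds an absolute constant.

Section 2 fixes the notation and works out two elementary examples. Section 3 contains the estimates for stochastic integrals. In Section 4 we deduce the approximation theorem and compare the argument with earlier ones.

**2. Formulation of the problem and notation.** We write $\mathcal S^k_+$ for the cone of real positive semidefinite $k\times k$ matrices, and $\mathcal D_n:=\{S\in\mathcal S^n_+:\operatorname{Tr}S=1\}$. For matrices, $\langle A,B\rangle:=\operatorname{Tr}[A^TB]$, $\|A\|$ is the associated norm, and $|A|$ is the operator norm. Negative powers of a singular matrix refer to its Moore–Penrose inverse.

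Let $\lambda\in(0,1)$ and $S_0\in\mathcal D_n$. A convex set $Q$ is a *$\lambda$-approximation* of $\mathcal D_n$ with center $S_0$ if
$$\lambda\mathcal D_n+(1-\lambda)S_0\subset Q\subset\mathcal D_n .$$
It has a *$(k,N)$-lift* if it is an affine image of the intersection of $(\mathcal S^k_+)^N$ with an affine subspace. The case $k=1$ is a linear program with $N$ inequalities. A *$(k,N)$-factorization* of a function $\mathsf M$ on a product of two finite sets is a representation
$$\mathsf M(x,y)=\sum_{j=1}^N\langle A_j(x),B_j(y)\rangle,\qquad A_j(x),B_j(y)\in\mathcal S^k_+ .$$

Let $W$ and $W'$ be independent $d$-dimensional Brownian motions, and set
$$X:=W(1),\qquad U:=W(1/2),\qquad \xi:=X-U,\qquad H:=XX^T-I_d .$$
Primes denote the same objects for $W'$. The entries of $H$ are the double integrals $H_{hi}=\int_0^1W_h\,dW_i+\int_0^1W_i\,dW_h$. For a square-integrable $M\ge0$ with $\mathrm E[M]>0$, put
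$$\mu_0:=\mathrm E[M],\qquad \mu_1:=\mathrm E[M\,X^TX'],\qquad \mu_2:=\mathrm E[M\langle H,H'\rangle].$$
The *defect* of $M$ is
$$\delta(M):=\frac{\mu_1^2}{\mu_0}-\mu_2 .$$

If $M$ is the density that shifts $X$ by $a$ and $X'$ by $a'$, then $\mu_1=a^Ta'$ and $\mu_2=(a^Ta')^2$. By Jensen's inequality, mixtures of such densities have $\delta(M)\le0$. In contrast, $M=(X^TX'+\sqrt{3d})^2$ has $\mu_0=4d$ and $\delta(M)=d(d-2)$. Weights of this second kind arise from $\mathcal D_n$, and we will show that their large defect rules out small factorizations.

**3. One-sided bounds for double stochastic integrals.** Theorem 3.1 bounds the defect in terms of projections of low rank. Theorem 3.3 combines $L$ instances of this bound, and it is the only result of this section needed in Section 4.

THEOREM 3.1. *Let $W,W',\vartheta,\vartheta'$ be independent. For $j\le N$, let $A_j$ and $B_j$ be bounded $\mathcal S^k_+$-valued Borel functions of $(X,\vartheta)$ and $(X',\vartheta')$, respectively. Assume that $M:=\sum_j\langle A_j,B_j\rangle$ has positive mean. Let $p_{jl}$ and $q_{jl}$, $l\le k$, be the columns of $A_j^{1/2}$ and $B_j^{1/2}$. Then there are orthogonal projections $\Pi_{jl}$ and $\Pi'_{jl}$ of $\mathbb R^d$ of rank at most $k$, which are Borel functions of $(U,X',\vartheta')$ and $(U',X,\vartheta)$, respectively, such that*
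$$\delta(M)\le8\sum_{j,l}\mathrm E\Big[q_{jl}^TA_jq_{jl}\,|\Pi_{jl}\xi|^2+p_{jl}^TB_jp_{jl}\,|\Pi'_{jl}\xi'|^2\Big].\tag{3.1}$$

Each of the two families of coefficients in (3.1) sums to $M$. The proof uses a conditional Cauchy–Schwarz inequality.

LEMMA 3.2. *Let $\mathcal G$ be a $\sigma$-field, $A$ a bounded $\mathcal S^k_+$-valued random variable, and $T$ a square-integrable random matrix with $k$ rows. Put $\bar A:=\mathrm E[A|\mathcal G]$. Then the columns of $\mathrm E[AT|\mathcal G]$ lie in the range of $\bar A$, and*
$$\big\|\bar A^{-1/2}\mathrm E[AT|\mathcal G]\big\|^2\le\mathrm E\big[\operatorname{Tr}[T^TAT]\,\big|\,\mathcal G\big].$$

PROOF. If $\Pi$ is the projection onto the kernel of $\bar A$, then $\mathrm E[\Pi A\Pi|\mathcal G]=0$, so $\Pi A=0$. This gives the first claim. For the second, take $S:=\bar A^{-1}\mathrm E[AT|\mathcal G]$ and expand $\mathrm E[\operatorname{Tr}[(T-S)^TA(T-S)]\,|\,\mathcal G]\ge0$. $\square$

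PROOF OF THEOREM 3.1. We suppress the index $j$ where no confusion can arise.

*Step* 1. Define
$$\bar A:=\mathrm E[A|U],\quad \alpha_i:=2\mathrm E[\xi_iA|U],\qquad \bar B:=\mathrm E[B|U'],\quad\beta_i:=2\mathrm E[\xi_i'B|U'].$$
By Lemma 3.2, the range of the symmetric matrix $\alpha_i$ lies in that of $\bar A$, and $\bar A^{-1/2}\alpha_i$ is bounded. The vector $\zeta:=\xi-U$ is standard Gaussian and independent of $X$. Since $2U=X-\zeta$ and $2\xi=X+\zeta$, we have
$$\mathrm E[\alpha_i]=2\mathrm E[U_i\bar A]=\mathrm E[X_iA],\qquad 2\mathrm E[U_h\alpha_i]=\mathrm E[H_{hi}A],\tag{3.2}$$
$$\alpha_i-2U_i\bar A=2\mathrm E[\zeta_iA|U].\tag{3.3}$$
The same statements hold for $B$.

Consider the square-integrable matrices
$$\Theta_0:=\bar A^{1/2}\bar B^{1/2},\qquad\Theta_1:=2\bar A^{-1/2}\Big(\sum_iU_i'\alpha_i\Big)\bar B^{1/2},\qquad\Theta_2:=2\bar A^{1/2}\Big(\sum_iU_i\beta_i\Big)\bar B^{-1/2}.$$
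They satisfy
$$\langle\Theta_0,\Theta_0\rangle=\langle\bar A,\bar B\rangle,\qquad\langle\Theta_0,\Theta_1\rangle=2\sum_iU_i'\langle\alpha_i,\bar B\rangle,$$
$$\langle\Theta_0,\Theta_2\rangle=2\sum_iU_i\langle\bar A,\beta_i\rangle,\qquad\langle\Theta_1,\Theta_2\rangle=4\sum_{h,i}U_hU_i'\langle\alpha_i,\beta_h\rangle .$$
Take expectations and sum over $j$. By independence and (3.2), the four expressions become $\mu_0$, $\mu_1$, $\mu_1$ and $\mu_2$. Polarization and the Cauchy–Schwarz inequality against $\Theta_0$ give
$$\mu_2=\frac14\sum_j\mathrm E\|\Theta_1+\Theta_2\|^2-\frac14\sum_j\mathrm E\|\Theta_1-\Theta_2\|^2\ge\frac{\mu_1^2}{\mu_0}-\frac14\sum_j\mathrm E\|\Theta_1-\Theta_2\|^2 .$$
With $Z:=\bar A^{-1/2}\big(\sum_i\alpha_i\beta_i\big)\bar B^{-1/2}$, it follows that
$$\delta(M)\le\frac12\sum_j\big(\mathrm E\|Z-\Theta_1\|^2+\mathrm E\|Z-\Theta_2\|^2\big).\tag{3.4}$$

*Step* 2. By (3.3) for $B$,
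$$(Z-\Theta_1)^T=2\bar B^{-1/2}\mathrm E[BT\,|\,U,U'],\qquad T:=\sum_i\zeta_i'\alpha_i\bar A^{-1/2}.$$
The vector $\zeta'$ is independent of $\mathcal H:=\sigma(U,X',\vartheta')$. Hence Lemma 3.2 yields
$$\mathrm E\|Z-\Theta_1\|^2\le4\sum_i\mathrm E\operatorname{Tr}\big[\bar A^{-1/2}\alpha_iB\alpha_i\bar A^{-1/2}\big]=4\sum_l\mathrm E\|\Gamma_l\|^2,\tag{3.5}$$
where $\Gamma_l$ is the $k\times d$ matrix with columns $\bar A^{-1/2}\alpha_iq_l$.

*Step* 3. By independence, $\bar A=\mathrm E[A|\mathcal H]$ and $\Gamma_l=2\bar A^{-1/2}\mathrm E[Aq_l\xi^T|\mathcal H]$. Let $\Pi_l$ be the projection onto the row space of $\Gamma_l$. It is $\mathcal H$-measurable and has rank at most $k$. Since $\Gamma_l=\Gamma_l\Pi_l$, Lemma 3.2 with $T=q_l(\Pi_l\xi)^T$ gives
$$\|\Gamma_l\|^2\le4\,\mathrm E\big[q_l^TAq_l\,|\Pi_l\xi|^2\,\big|\,\mathcal H\big].$$
Insert this in (3.5). The term $Z-\Theta_2$ is treated symmetrically, and (3.1) follows from (3.4). $\square$

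THEOREM 3.3. *There is an absolute constant $c_0>0$ with the following property. Let $d,L\ge1$ be integers, let $R:=4^Ld$, and let $\gamma$ be an integer with $2^L\sqrt d\le\gamma\le R$. Consider*
$$\mathsf M\big((u,\sigma),(v,\tau)\big):=(u^Tv+\sigma+\tau)^2+\gamma^2,$$
*where $u,v\in\mathbb Z^d$ have entries in $[-2^L,2^L]$, and $\sigma,\tau$ are integers in $[-5R,5R]$. If $\mathsf M$ has a $(k,N)$-factorization, then*
$$kL+\log N\ge c_0\,L\,\frac{4^Ld^2}{\gamma^2}.$$

REMARK 3.4. Each of $L$ scales will produce a defect. Treating the scales separately would cost a term $\log N$ at each of them, and the factor $L$ would be lost. We therefore regard the projections of all scales as one adapted control, so that $\log N$ is paid only once.

The estimate that permits this is a version of Lemma 3.2 in [6], with the rank in place of the dimension. The sum in its exponent is a double stochastic integral plus its Itô correction.

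LEMMA 3.5. *Let $W$ be a $d$-dimensional Brownian motion with respect to a filtration $\mathbb F$. Let $b$ be an $\mathbb F$-progressively measurable $d\times d$ matrix process with $|b|\le1$ and $\|b\|^2\le k$. Put $Y^r:=\int_{r-1/2}^rb\,dW$. Then*
$$\mathrm E\exp\Big(\frac12\sum_{r=1}^L|Y^r|^2\Big)\le2^{kL/2}.$$
*Consequently, for any family of $J$ such processes,*
$$\mathrm E\max_{i\le J}\sum_{r=1}^L|Y_i^r|^2\le2\log J+kL\log2.\tag{3.6}$$

PROOF. For $s\in[r-1/2,r]$, set $h(s):=(1-r+s)^{-1}$ and
$$f(s,y):=h(s)^{k/2}\exp\big(h(s)|y|^2/2\big).$$
This is the value obtained by using a fixed projection of rank $k$ whose range contains $y$. For every matrix $\beta$ with $|\beta|\le1$ and $\|\beta\|^2\le k$,
$$\partial_sf+\tfrac12\operatorname{Tr}[\beta\beta^TD^2_{yy}f]=\tfrac12f\Big(h\,(\|\beta\|^2-k)+h^2\,(|\beta^Ty|^2-|y|^2)\Big)\le0 .$$
By Itô's formula and Fatou's lemma, $f\big(s,\int_{r-1/2}^sb\,dW\big)$ is a supermartingale. Therefore
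$$\mathrm E\big[\exp(|Y^r|^2/2)\,\big|\,\mathcal F(r-1/2)\big]\le f(r-1/2,0)=2^{k/2}.$$
Iterating over $r$ proves the first claim. For (3.6), use Jensen's inequality and bound the maximum of the exponentials by their sum. $\square$

PROOF OF THEOREM 3.3. Fix a factorization $(A_j,B_j)$. Let $p_{jl}(u,\sigma)$ and $q_{jl}(v,\tau)$ be the columns of the square roots of the factors.

*Step* 1: *An experiment for each scale.* For $r=1,\dots,L$, let $X^r,U^r,\xi^r$ be the variables of Section 2 formed from the increments of $W$ on $[r-1,r]$. Let $\chi^r\in\{-1,1\}^d$ be the vector of signs of $X^r$. Define the primed variables in the same way, and put
$$u:=\sum_{h=1}^L2^{L-h}\chi^h,\qquad v:=\sum_{h=1}^L2^{L-h}\chi'^h .$$
Let $\rho$ be uniform on the integers of $[-R,R]$, and let $\omega,\omega'$ be uniform on the integers of $[-\gamma,\gamma]$. We take $W,W',\rho,\omega,\omega'$ independent.

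Fix $r$ and let $r':=L+1-r$. We expose the leading digits
$$\hat u:=\sum_{h<r}2^{L-h}\chi^h,\qquad\hat v:=\sum_{h<r'}2^{L-h}\chi'^h,$$
and define
$$\sigma_r:=2\gamma+\omega+\rho-(u-\hat u)^T\hat v,\qquad\tau_r:=2\gamma+\omega'-\rho-\hat u^Tv.\tag{3.7}$$
Both lie in $[-5R,5R]$. They cancel all terms of $u^Tv$ that involve exposed digits:
$$t_r:=u^Tv+\sigma_r+\tau_r=4\gamma+\omega+\omega'+\ell_r,\qquad\ell_r:=(u-\hat u)^T(v-\hat v).$$
With $\eta:=2^{L-1}$, we have $\ell_r=\eta D^TD'$, where
$$D:=\sum_{h\ge r}2^{r-h}\chi^h,\qquad D':=\sum_{h\ge r'}2^{r'-h}\chi'^h .$$
The factor $\eta$ does not depend on $r$, because the digits of $u$ and $v$ are exposed in opposite order.

The entries of $D$ and $D'$ are independent, symmetric and bounded by $2$, with variance at most $4/3$. Thus
$$\mathrm E[\ell_r^2]\le2\eta^2d\le\gamma^2/2,\qquad\mathrm E[\ell_r^4]\le3(16\eta^2d)^2=768\,\eta^4d^2.\tag{3.8}$$

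*Step* 2: *The defect at one scale.* Condition on $(\hat u,\hat v,\rho)$. Then $(u,\sigma_r)$ is a function of $X^r$ and $\vartheta:=((\chi^h)_{h>r},\omega)$. Likewise, $(v,\tau_r)$ is a function of $X'^{r'}$ and $\vartheta':=((\chi'^h)_{h>r'},\omega')$. So Theorem 3.1 applies to
$$M_r:=t_r^2+\gamma^2=\sum_j\langle A_j(u,\sigma_r),B_j(v,\tau_r)\rangle,$$
with $X^r$ and $X'^{r'}$ in the roles of $X$ and $X'$.

We compute the defect. By (3.8) and $\mathrm E[\omega^2]\le2\gamma^2/3$, we have $\mu_0\le19\gamma^2$. Averaging over $\omega$ and $\omega'$ turns $M_r$ into a constant plus $8\gamma\ell_r+\ell_r^2$. By symmetry, only $8\gamma\ell_r$ contributes to $\mu_1$, and only $\ell_r^2$ contributes to $\mu_2$.

Let $\kappa:=2/\pi$, and let $e_i$ be the standard basis vectors. Then
$$\mathrm E[D_iX^r]=\sqrt\kappa\,e_i,\qquad\mathrm E[D_iD_hH]=\kappa(e_ie_h^T+e_he_i^T)\quad(i\ne h).$$
Also $\mathrm E[D_i^2H]=0$, since $\mathrm E[D_i^2|X^r]$ is constant. Hence
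$$\mu_1=8\gamma\eta\kappa d,\qquad\mu_2=2\kappa^2\eta^2d(d-1),$$
and
$$\delta(M_r)\ge\Big(\frac{64}{19}-2\Big)\kappa^2\eta^2d^2\ge\frac25\eta^2d^2 .$$
Averaging (3.1) over the conditioning gives
$$\tfrac25\eta^2d^2\le8(\mathcal E_r+\mathcal E_r').\tag{3.9}$$
Here
$$\mathcal E_r:=\mathrm E\sum_{j,l}q_{jl}(v,\tau_r)^TA_j(u,\sigma_r)\,q_{jl}(v,\tau_r)\,|\Pi^r_{jl}\xi^r|^2,$$
where $\Pi^r_{jl}$ is a function of $(\hat u,\hat v,\rho,U^r,X'^{r'},\vartheta')$. The term $\mathcal E_r'$ is defined symmetrically.

*Step* 3: *Large values of $\ell_r$.* On the event $\{|\ell_r|>200\gamma\}$,
$$M_r\le2\ell_r^2\le\frac{2\ell_r^4}{(200\gamma)^2}.$$
The sum inside $\mathcal E_r$ is at most $M_r|\xi^r|^2$. By symmetry, the conditional mean of $|\xi^r|^2$ given all the signs is $d/2$. By (3.8) and $\gamma^2\ge4\eta^2d$, this event contributes at most $\eta^2d^2/80$ to $\mathcal E_r$. The same holds for $\mathcal E'_r$.

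Let $\mathcal R_r$ and $\mathcal R'_r$ be the contributions of the complementary event, on which $|t_r|\le206\gamma$. Then (3.9) implies
$$\tfrac15\eta^2d^2\le8(\mathcal R_r+\mathcal R'_r).\tag{3.10}$$

*Step* 4: *Adding the scales.* For fixed integers $|\tau|\le5R$ and $|t|\le206\gamma$, put
$$w_{jl}(\tau,t):=q_{jl}(v,\tau)^TA_j(u,\,t-\tau-u^Tv)\,q_{jl}(v,\tau),$$
with the value $0$ if $|t-\tau-u^Tv|>5R$. These nonnegative random variables do not depend on $r$, and
$$\sum_{j,l}w_{jl}(\tau,t)\le t^2+\gamma^2\le207^2\gamma^2.\tag{3.11}$$

By (3.7), $\tau_r=\tau$ is equivalent to $\rho=2\gamma+\omega'-\tau-\hat u^Tv$. Let $\Pi^r_{jl}(\tau)$ be obtained from $\Pi^r_{jl}$ by substituting this value of $\rho$, and let it be $0$ if the value is out of range. Then $\Pi^r_{jl}(\tau)$ is $\mathcal F(r-1/2)$-measurable, where $\mathcal F(s)$ is generated by $W$ up to time $s$, the whole path $W'$, and $\omega'$. Note that $W$ is a Brownian motion in this filtration.

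Given $(W,W',\omega')$, the pair $(\tau_r,t_r)$ is an injective function of the uniform pair $(\rho,\omega)$. Therefore
$$\mathcal R_r\le\frac1{(2R+1)(2\gamma+1)}\sum_{|\tau|\le5R}\ \sum_{|t|\le206\gamma}\mathrm E\sum_{j,l}w_{jl}(\tau,t)\,|\Pi^r_{jl}(\tau)\xi^r|^2 .$$
There are at most $1030(2R+1)(2\gamma+1)$ pairs $(\tau,t)$. Summing over $r$ and using (3.11), we obtain
$$\sum_{r=1}^L\mathcal R_r\le1030\cdot207^2\gamma^2\,\max_\tau\,\mathrm E\max_{j,l}\sum_{r=1}^L|\Pi^r_{jl}(\tau)\xi^r|^2 .$$
For fixed $\tau,j,l$, the process that equals $\Pi^r_{jl}(\tau)$ on $(r-1/2,r]$ and vanishes elsewhere is admissible in Lemma 3.5. So (3.6), with $J=Nk$, gives
$$\sum_r\mathcal R_r\le C_1\gamma^2(kL+\log N)$$
for an absolute constant $C_1$.

The same bound holds for $\sum_r\mathcal R'_r$. In that case one conditions on $(W,W',\omega)$ and changes variables from $(\rho,\omega')$ to $(\sigma_r,t_r)$. For a fixed value $\sigma$ of $\sigma_r$, we have
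$$\rho=\sigma-2\gamma-\omega+(u-\hat u)^T\hat v,$$
which involves $W'$ only up to time $r'-1$. The resulting controls are therefore adapted for $W'$.

Summing (3.10) over $r$ now yields $\frac15L\eta^2d^2\le16C_1\gamma^2(kL+\log N)$, which proves the theorem. $\square$

**4. Application to approximations of the semidefinite cone.** We now translate Theorem 3.3 into a statement about lifts and give matching constructions.

THEOREM 4.1. *There are absolute constants $c,C>0$ such that the following hold for all $n\ge2$, $k\ge1$ and $\lambda\in(0,1)$.*

(a) *Suppose that $k\le c\lambda n$. If a $\lambda$-approximation of $\mathcal D_n$, with any center, has a $(k,N)$-lift, then*
$$\log N\ge c\,n\log\frac1{1-\lambda}.$$

(b) *Some $\lambda$-approximation with center $I_n/n$ is a polytope with $N$ vertices, where*
$$\log N\le C\Big(n\log\frac1{1-\lambda}+\log n\Big).$$
*In particular, it has a $(k,N)$-lift for every $k$.*

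(c) *If $\lambda n\le k\le n$, some $\lambda$-approximation with center $I_n/n$ has a $(k,n^4)$-lift.*

4.1. *The lower bound.* Let $Q$ be a $\lambda$-approximation with center $S_0$ that has a $(k,N)$-lift. By taking $c$ small, we may assume that $\lambda n$ exceeds any given constant.

*Step* 1: *From lifts to factorizations.* We recall the argument of [13] and [9]. Replace $(\mathcal S^k_+)^N$ by its smallest face containing the feasible set of the lift. This face is a product of $N$ semidefinite cones of size at most $k$, and the feasible set meets its relative interior.

By conic duality, an affine function that is nonnegative on $Q$ can be written on the feasible set as $\sum_j\langle A_j,B_j\rangle+b_0$. Here $(A_j)$ is the lifted point, while the $B_j\in\mathcal S^k_+$ and $b_0\ge0$ depend only on the function. Hence the table of values of finitely many such functions at finitely many points of $Q$ has a $(k,N+1)$-factorization.

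*Step* 2: *Embedding the kernel.* Set $\varepsilon:=(1-\lambda)/\lambda$ and
$$d:=\lfloor n/4\rfloor,\qquad L:=\max\{1,\lfloor\log_4(1/\varepsilon)\rfloor\},\qquad\gamma:=\big\lceil40\cdot2^L\sqrt{d/\lambda}\big\rceil .$$
We have $2^L\sqrt d\le\gamma\le R=4^Ld$ as soon as $\lambda d\ge400$.

The eigenvectors of $S_0$ with eigenvalue at most $2/n$ span a space of dimension greater than $n/2\ge d+4$. Identify a subspace of it with $\mathbb R^{d+4}$. To the arguments of $\mathsf M$ we associate the unit vectors
$$x:=\frac{(u,\ \sigma/\sqrt R,\ \sqrt R,\ x_*,\ 0)}{\sqrt{27R}},\qquad y:=\frac{(v,\ \sqrt R,\ \tau/\sqrt R,\ 0,\ y_*)}{\sqrt{27R}} .$$
The numbers $x_*,y_*\ge0$ are chosen to make the norms equal to one. This is possible because $|u|^2,|v|^2\le R$ and $\sigma^2,\tau^2\le25R^2$. With $\delta_0:=\gamma^2/(27R)^2$, we have
$$(x^Ty)^2+\delta_0=\mathsf M/(27R)^2 .$$

Since $4^L\varepsilon\le4/\lambda$ and $d\le n/4$,
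$$\frac{2\varepsilon}n(27R)^2\le\frac{1458\cdot4^Ld}\lambda\le\gamma^2 .$$
Thus $\lambda\delta_0\ge2(1-\lambda)/n\ge(1-\lambda)y^TS_0y$. The affine function
$$S\mapsto y^TSy+\lambda\delta_0-(1-\lambda)y^TS_0y$$
is therefore nonnegative on $Q$. At the point $\lambda xx^T+(1-\lambda)S_0\in Q$, it takes the value $\lambda\mathsf M/(27R)^2$. By Step 1, $\mathsf M$ has a $(k,N+1)$-factorization.

*Step* 3: *Conclusion.* Since $\gamma\le41\cdot2^L\sqrt{d/\lambda}$, Theorem 3.3 gives
$$2kL+\log N\ge kL+\log(N+1)\ge c_1L\lambda n$$
for an absolute constant $c_1>0$. If $k\le c_1\lambda n/3$, then $\log N\ge c_1L\lambda n/3$.

It remains to check that $\log\frac1{1-\lambda}\le5\lambda L$. For $\lambda\le4/5$, the left side is at most $\lambda/(1-\lambda)\le5\lambda$. For $\lambda>4/5$, it equals $\log(1+1/\varepsilon)\le\log(2\cdot4^{L+1})\le4L$. This proves part (a). $\square$

4.2. *The upper bounds.* These rest on two standard averaging constructions. All centers in this subsection are multiples of the identity. By convexity, a $\lambda'$-approximation is also a $\lambda$-approximation for $\lambda\le\lambda'$.

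*Step* 1: *Cubature.* Let $d,p\ge1$. By Carathéodory's theorem, some probability measure on at most $\binom{d+2p+1}{d-1}+1$ unit vectors $w_i\in\mathbb R^d$ has the same moments of degree $2p+2$ as the uniform measure on the sphere. For a unit vector $x$, the mean of $(x^Tw)^{2p}ww^T$ under either measure is a positive multiple of $I_d+2p\,xx^T$. Hence
$$\operatorname{conv}\{w_iw_i^T\}\ \text{ is a }\ \frac{2p}{d+2p}\text{-approximation of }\mathcal D_d.\tag{4.1}$$

For $\lambda>2/3$, take $d=n$ and $p=\lceil\lambda n/(2(1-\lambda))\rceil$. The number of vertices is at most $(C/(1-\lambda))^n$, which gives (b) in this range.

*Step* 2: *Random subspaces.* Let $d\le n$, and let $Q_0$ be a $\theta$-approximation of $\mathcal D_d$. We allow $\theta=1$, in which case $Q_0=\mathcal D_d$. For an $n\times d$ isometry $O$, put $\Pi:=OO^T$ and
$$\Phi_O(S):=\frac nd\Big(\theta\,\Pi S\Pi+\frac{1-\theta}d\operatorname{Tr}[\Pi S]\,\Pi\Big).$$
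For $S\in\mathcal D_n$, this is a nonnegative multiple of a point of $OQ_0O^T$.

The Haar average $\Phi$ of these maps preserves traces and commutes with orthogonal conjugation. So $\Phi(S)=\alpha S+(1-\alpha)I_n/n$ on $\mathcal D_n$, for some $\alpha$. For a unit vector $x$, we have $\mathrm E[(x^T\Pi x)^2]=\frac{d(d+2)}{n(n+2)}$. Evaluating $x^T\Phi(xx^T)x$ gives
$$\alpha+\frac{1-\alpha}n=\Big(\theta+\frac{1-\theta}d\Big)\frac{d+2}{n+2}\ge\frac{\theta d}n+\frac1n\Big(1-\frac{\theta d}n\Big).$$
Thus $\alpha\ge\theta d/n$.

By Carathéodory's theorem, $\Phi$ is a convex combination of at most $n^4$ maps $\Phi_{O_i}$. It follows that
$$\operatorname{conv}\bigcup_iO_iQ_0O_i^T$$
is a $(\theta d/n)$-approximation of $\mathcal D_n$.

The choice $d=k$ and $Q_0=\mathcal D_k$ proves (c). For $\lambda\le2/3$, take $d=\lceil3\lambda n/2\rceil$, and let $Q_0$ be the polytope (4.1) with $p=d$. Then $\theta=2/3$, and $Q_0$ has at most $8^d$ vertices. The resulting polytope has at most $n^48^d$ vertices, which completes the proof of (b). $\square$

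4.3. *Comparison with earlier work and remaining questions.* The bounds of [7] and [11] come from hypercontractive estimates for the individual factors. Such estimates are two-sided. Theorem 3.1 bounds $\mu_2$ only from below, and its error is linear in $k+\log N$.

For $k=1$, Theorem 3.1 is related to the inequalities of Chakrabarti and Regev [5] and Vidick [12], which show that an inner product cannot concentrate on a large product set. Shifting the inner product by extra coordinates is a standard device in that literature. Montanaro [10] used [5] to prove that $\Omega(n)$ classical bits are needed to simulate measurements on $n$-dimensional quantum states. His result is the closest precursor we know of the case $k=L=1$ of Theorem 3.3.

Products of conditional means are analyzed as martingales in [8], and Wang [14] exploits a Gaussian moment that cancels over a whole partition into product sets. Step 4 in the proof of Theorem 3.3 plays the role of the chain rule in information-theoretic bounds for linear programs such as [4]. The new ingredients here are the inequality for matrix factors and the construction (3.7), which produces a defect at every scale while comparing all scales under one measure.

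Three questions are not settled. First, our constant $c$ is very small, so Theorem 4.1(a) says nothing about small dimensions such as $n=3$. Second, we do not treat block sizes between $c\lambda n$ and $\lambda n$; Averkov [1] showed that exact lifts require $k\ge n$. Third, [7] and [11] also consider approximation in the weaker sense of Gaussian width, and we do not improve those results.
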